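\documentclass{amsart}
\usepackage{amssymb,amsthm,amscd}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title[A Grothendieck space without $c_0$]{A nonreflexive Grothendieck space that does not contain $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove in ZFC that there is an infinite-dimensional Grothendieck space with the Schur property and the Radon--Nikod\'ym property. This gives negative answers to the long-standing questions whether every nonreflexive Grothendieck space contains $c_0$ and whether every Grothendieck space has Pe\l czy\'nski's property (V).

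The example is a special case of an embedding theorem: for every $\varepsilon>0$, every Banach space $Y$ lies isometrically in a Grothendieck $\mathcal L_{\infty,1+\varepsilon}$-space $X$ such that $X/Y$ has the Schur and Radon--Nikod\'ym properties. The space $X$ is an iterated push-out that retains a small fragment of $1$-separable injectivity.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ is a \emph{Grothendieck space} if every weak$^*$ null sequence in $X^*$ is weakly null. Reflexive spaces are trivial examples, and Grothendieck \cite{grothendieck} proved that $\ell_\infty$ is another. Further examples are the von Neumann algebras \cite{pfitzner}, the space $H^\infty$ \cite{bourgain}, and the \emph{$1$-separably injective} spaces \cite{book}. The last are the spaces $X$ such that, for separable $A_0\subset A_1$, each operator $A_0\To X$ has an extension to $A_1$ of equal norm.

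It is natural to ask how much of $\ell_\infty$ must be present in a nonreflexive Grothendieck space. It need not be all of it. Haydon \cite{haydon} constructed an infinite-dimensional Grothendieck space $C(K)$ with no copy of $\ell_\infty$, and under the Continuum Hypothesis Talagrand \cite{talagrand} obtained one that does not even have $\ell_\infty$ as a quotient. Avil\'es and Koszmider \cite{AK} showed that, under Martin's Axiom and the negation of the Continuum Hypothesis, even an infinite-dimensional $1$-separably injective space can omit $\ell_\infty$.

All these spaces have Pe\l czy\'nski's \emph{property (V)} \cite{pelczynski}: every operator defined on them which is not weakly compact is an isomorphism on some copy of $c_0$. Does every Grothendieck space have property (V)? Does every nonreflexive Grothendieck space at least contain $c_0$? These questions go back to the 1970s (see \cite{diestel,DU}), and they are among the basic open problems in the survey of Gonz\'alez and Kania \cite{GK}. We know of no earlier answer, even under additional set-theoretic assumptions.

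Our main result is that both answers are negative, in ZFC. \emph{There is an infinite-dimensional Grothendieck space in which every weakly convergent sequence converges in norm} (Corollary~\ref{main-result}). Besides this, the Schur property, the space has the Radon--Nikod\'ym property. More generally, \emph{every Banach space $Y$ embeds isometrically in a Grothendieck space $X$ such that $X/Y$ has these two properties} (Theorem~\ref{embedding}). In particular, every space without $c_0$ is a subspace of a Grothendieck space without $c_0$.

To see where the example comes from, consider the following properties of a nonreflexive Banach space $X$:
\begin{enumerate}
\item $X$ is $1$-separably injective.
\item Operators into $X$ extend between finite-dimensional spaces with an increase in norm by a factor of at most $1.01$, and every flat sequence in $X$ (Definition~\ref{flat}) is contained in a ball of radius $1$.
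\item $X$ is a Grothendieck space.
\item $X$ contains $\ell_\infty$.
\item $X$ has property (V).
\item $X$ contains $c_0$.
\end{enumerate}
The implications $1\Rightarrow3$ and $1\Rightarrow5\Rightarrow6$ are known \cite{book}, and $1\Rightarrow4$ is undecidable \cite{AK}. Property 1 is equivalent to the statement that countably many pairwise intersecting closed balls always have a common point, cf.\ \cite{AK,book}, and from this $1\Rightarrow2$ is immediate. We prove that $2\Rightarrow3$ and $2\not\Rightarrow6$.

Like the Boolean algebra studied in \cite{AK}, our space is a transfinite iteration of push-outs, and most of the work consists in showing what such an iteration cannot create. The closest precedent is the theorem of Bourgain and Pisier \cite{BP}, extended to nonseparable spaces by L\'opez-Abad \cite{LA}: every Banach space $Y$ embeds in an $\mathcal L_\infty$-space $X$ such that $X/Y$ has the Schur and Radon--Nikod\'ym properties. From \cite{BP} we take the essential idea of forming push-outs along operators of norm at most a fixed $\eta<1$. To their finite-dimensional steps we add steps of a second kind, each of which attaches one new vector to infinitely many old ones. The new vector takes the role that the supremum of a disjoint sequence has in \cite{haydon}. It obstructs weak$^*$ convergence for the same reason that $c_0$ is not complemented in $c$ with a constant smaller than $2$.

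The argument of \cite{BP} relies on approximation by finite-dimensional initial stages, which the new steps destroy. Its replacement is the notion of a tame functional and the density of such functionals (Lemma~\ref{density}), which yield a perturbation principle in the dual of $X/Y$ (Theorem~\ref{principle}). The implication $2\Rightarrow3$ is proved in the last section and does not depend on the construction.

Scalars are real, operators are bounded and linear, and $B_X$ is the closed unit ball of $X$.

\section{Filtrations by push-outs}

Let $S$ be a closed subspace of a Banach space $B$, and let $u:S\To X$ be an operator with $\|u\|\le1$. The \emph{push-out} is the space
$$X'=(X\oplus_1B)/\{(us,-s):s\in S\}.$$
The two natural maps into $X'$ give a commutative diagram
$$
\begin{CD}
X @>>> X'\\
@A{u}AA @AA{v}A\\
S @>>> B.
\end{CD}
$$
The upper arrow is an isometric embedding, because $\|x+us\|+\|s\|\ge\|x\|$, and we treat it as an inclusion. Then $X'=X+v(B)$, $\|v\|\le1$ and $v|_S=u$. Functionals on $X'$ correspond to the pairs $(f,\varphi)\in X^*\times B^*$ with $\varphi|_S=f\circ u$, and
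\begin{equation}\label{dualpushout}
\|(f,\varphi)\|=\max\{\|f\|,\|\varphi\|\}.
\end{equation}
Moreover, if $\|us\|\ge c\|s\|$ for all $s\in S$, where $0<c\le1$, then
\begin{equation}\label{below}
\|vb\|=\inf_{s\in S}\big(\|us\|+\|b-s\|\big)\ge c\|b\|\qquad(b\in B).
\end{equation}

\begin{defn}\label{flat}
A sequence $(y_n)_{n\ge0}$ in a Banach space $X$ is flat if
\begin{enumerate}
\item $y_0=0$ and $\|y_n-y_m\|\le 8/5$ for all $n,m$,
\item for every $f\in B_{X^*}$, the set $\{n:|f(y_n)|>1/10\}$ is finite.
\end{enumerate}
A center of the sequence is a vector $z$ with $\|z-y_n\|\le1$ for all $n$.
\end{defn}

By the Hahn--Banach theorem, flatness does not depend on the ambient space. A flat sequence need not be weakly null, and this is what allows nontrivial flat sequences to exist in a Schur space.

A center can be added by a push-out. Given a flat sequence $(y_n)$ in $X$, let $B=\ell_1$ with unit vector basis $(b_n)_{n\ge0}$, and put
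\begin{equation}\label{flatdata}
S=\Big\{\sum a_nb_n:\sum a_n=0\Big\},\qquad u\Big(\sum a_nb_n\Big)=-\sum a_ny_n.
\end{equation}
If $f\in B_{X^*}$, the numbers $f(y_n)$ lie in an interval of length $8/5$. Subtracting its midpoint from each of them does not change $\sum a_nf(y_n)$ when $\sum a_n=0$. Hence $\|u\|\le4/5$. In the push-out, the vector $z=v(b_0)$ satisfies $v(b_n)=z-y_n$, so it is a center. We have $X'=X\oplus\R z$, and
\begin{equation}\label{flatnorm}
\|f\circ v\|=\sup_n|f(z)-f(y_n)|\qquad(f\in (X')^*).
\end{equation}

For the rest of the paper we fix constants
$$1<\lambda\le1.01,\qquad \eta=1/\lambda,\qquad \rho=1-\eta .$$
Note that $0<\rho<1/20$.

\begin{defn}\label{filtered}
A Banach space $X$ is $\eta$-filtered over a closed subspace $Y$ if there is an increasing chain $(X_\alpha)_{\alpha\le\xi}$ of closed subspaces such that:
\begin{enumerate}
\item $X_0=Y$ and $X_\xi=X$;
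\item $X_\beta$ is the closure of $\bigcup_{\alpha<\beta}X_\alpha$ when $\beta$ is a limit ordinal;
\item each $X_{\alpha+1}$ is the push-out of a pair $S_\alpha\subset B_\alpha$ along an operator $u_\alpha:S_\alpha\To X_\alpha$, and one of the following holds:
\begin{enumerate}
\item (finite step) $B_\alpha$ is finite-dimensional and $\|u_\alpha\|\le\eta$;
\item (flat step) $S_\alpha$, $B_\alpha$ and $u_\alpha$ are given by \eqref{flatdata} for a flat sequence $(y^\alpha_n)$ in $X_\alpha$.
\end{enumerate}
\end{enumerate}
\end{defn}

We write $v_\alpha:B_\alpha\To X_{\alpha+1}$ for the map of the push-out, and $z_\alpha$ for the center added at a flat step. We put $\eta_\alpha=\eta$ at finite steps and $\eta_\alpha=4/5$ at flat steps, so that $\|u_\alpha\|\le\eta_\alpha\le\eta$. Transfinite induction and \eqref{dualpushout} give
\begin{equation}\label{norm}
\|f\|=\max\Big\{\|f|_Y\|,\ \sup_{\alpha<\beta}\|f\circ v_\alpha\|\Big\}\qquad(f\in X_\beta^*).
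\end{equation}

Recall that $X$ is an $\mathcal L_{\infty,C}$-space if each of its finite-dimensional subspaces is contained in a subspace that is $C$-isomorphic to some $\ell_\infty^n$.

\begin{prop}\label{exists}
For every Banach space $Y$ there is an infinite-dimensional space $X$, of cardinality at most $(|Y|+2)^{\aleph_0}$, which is $\eta$-filtered over $Y$ and satisfies:
\begin{enumerate}
\item[(E)] if $S\subset B$ are finite-dimensional, every operator $u:S\To X$ has an extension to $B$ of norm at most $\lambda\|u\|$;
\item[(C)] every flat sequence in $X$ has a center in $X$.
\end{enumerate}
Moreover, $X$ is an $\mathcal L_{\infty,C}$-space for every $C>\lambda$.
\end{prop}

\begin{proof}
Let $\kappa=(|Y|+2)^{\aleph_0}$. A \emph{task} in a space $W$ is either a flat sequence in $W$, or a finite-dimensional pair $S\subset B$ together with an operator $S\To W$ of norm at most $\eta$. Up to isometry there are only $\mathfrak c$ such pairs. So if $|W|\le\kappa$, there are at most $\kappa$ tasks in $W$.

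We build a chain whose steps are grouped in $\omega_1$ consecutive blocks of length $\kappa$. At the beginning of a block we list, with repetitions if necessary, all tasks in the space constructed so far, and during the block we form the corresponding push-outs one at a time. Since $\kappa^{\aleph_0}=\kappa$, all the spaces have cardinality at most $\kappa$. Every countable subset of the final space $X$ is already present at the beginning of some block. Therefore every task in $X$ has been treated. This gives (C), and it gives (E) after rescaling $u$ to have norm $\eta$. The steps with $S=\{0\}$ and $B=\ell_\infty^n$ show that $X$ is infinite-dimensional.

Finally, let $E\subset X$ be finite-dimensional and $C>\lambda$. There are a subspace $S$ of some $\ell_\infty^n$ and an isomorphism $u:S\To E$ with $C^{-1}\|s\|\le\|us\|\le\eta\|s\|$. When this task is treated, we obtain a subspace $v(\ell_\infty^n)\supset E$, which is $C$-isomorphic to $\ell_\infty^n$ by \eqref{below}.
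\end{proof}

\section{The tame functionals}

In this section and the next, $X$ is any space that is $\eta$-filtered over $Y$, and we keep the notation of Definition~\ref{filtered}. For $\beta\le\xi$ let
$$K_\beta=\big\{f\in B_{X_\beta^*}: f|_Y=0\text{ and }|f(z_\alpha)|\le 17/20\text{ for every flat step }\alpha<\beta\big\}.$$
This set is convex, symmetric and weak$^*$ compact, and restriction maps $K_\beta$ into $K_\gamma$ for $\gamma\le\beta$. We call $f\in K_\beta$ \emph{tame} if
$$\|f\circ v_\alpha\|\le\eta_\alpha\quad\text{for all but finitely many }\alpha<\beta.$$
The tame functionals form a convex subset $T_\beta$ of $K_\beta$.

\begin{lem}\label{extension}
If $\gamma\le\beta\le\xi$, every $g\in T_\gamma$ extends to an element of $T_\beta$.
\end{lem}

\begin{proof}
We extend $g$ recursively, keeping its norm at most $1$. At limit stages we extend by continuity. If $g$ is defined on $X_\alpha$, then $\|g\circ u_\alpha\|\le\eta_\alpha$. Take a Hahn--Banach extension $\varphi\in B_\alpha^*$ of $g\circ u_\alpha$, and use the pair $(g,\varphi)$ to define $g$ on $X_{\alpha+1}$. In the end $\|g\circ v_\alpha\|\le\eta_\alpha$ whenever $\gamma\le\alpha<\beta$. In particular $|g(z_\alpha)|\le4/5$ at the flat steps in this range.
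\end{proof}

\begin{lem}\label{density}
For every $\beta\le\xi$, the set $T_\beta$ is weak$^*$ dense in $K_\beta$.
\end{lem}

\begin{proof}
We use induction on $\beta$, starting from $T_0=K_0=\{0\}$. Fix $f\in K_\beta$, a finite set $F\subset X_\beta$ and $\varepsilon>0$. We look for $g\in T_\beta$ with $|g(x)-f(x)|<\varepsilon$ for all $x\in F$.

Suppose that $\beta$ is a limit ordinal. All functionals involved have norm at most $1$, so after a small perturbation of $F$ we may assume that $F\subset X_\gamma$ for some $\gamma<\beta$. Now apply the inductive hypothesis to $f|_{X_\gamma}$, and then Lemma~\ref{extension}.

Suppose that $\beta=\alpha+1$. Multiplying $f$ by a scalar slightly smaller than $1$, we may assume that $\|f\|\le1-\delta$ for some $0<\delta<1/20$. Tameness allows an exception at $\alpha$. So an extension to $X_\beta$ of an element of $T_\alpha$ is tame as soon as it belongs to $K_\beta$.

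Case 1: $\alpha$ is a finite step. Let $\pi$ be a projection of $B_\alpha$ onto $S_\alpha$. For $g\in T_\alpha$ put
$$\varphi_g=f\circ v_\alpha+(g-f|_{X_\alpha})\circ u_\alpha\circ\pi .$$
Since $\varphi_g|_{S_\alpha}=g\circ u_\alpha$, the pair $(g,\varphi_g)$ is a functional on $X_\beta$. Let $g$ run through a net in $T_\alpha$ that converges weak$^*$ to $f|_{X_\alpha}$. As $B_\alpha$ is finite-dimensional, $\varphi_g\to f\circ v_\alpha$ in norm. Hence eventually $\|\varphi_g\|\le1$, and then $(g,\varphi_g)\in T_\beta$. These functionals converge weak$^*$ to $f$, because $X_\beta=X_\alpha+v_\alpha(B_\alpha)$.

Case 2: $\alpha$ is a flat step. Write $z=z_\alpha$ and $y_n=y_n^\alpha$. We shall arrange that $g(z)=f(z)$, so we may assume that $F\subset X_\alpha$. Fix an integer $m\ge6/\delta$ and put $n_0=0$. For $i=1,\dots,m$ we choose first $g_i\in T_\alpha$ and then $n_i>n_{i-1}$ such that
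\begin{enumerate}
\item[(a)] $|g_i(x)-f(x)|<\varepsilon$ for $x\in F$,
\item[(b)] $|g_i(y_n)-f(y_n)|<\delta/2$ for $n\le n_{i-1}$,
\item[(c)] $|g_i(y_n)|\le1/10$ for $n>n_i$.
\end{enumerate}
The inductive hypothesis provides $g_i$ with (a) and (b), and flatness provides $n_i$. Since $|f(z)-f(y_n)|\le1-\delta$ and $|f(z)|\le17/20$, we have
$$
|f(z)-g_i(y_n)|\le
\begin{cases}
1-\delta/2&\text{if }n\le n_{i-1},\\
17/20+8/5<3&\text{if }n_{i-1}<n\le n_i,\\
19/20\le1-\delta/2&\text{if }n>n_i.
\end{cases}
$$
For a given $n$, the middle case occurs for at most one $i$. So the average $g=\frac1m\sum_{i=1}^m g_i$, which belongs to $T_\alpha$, satisfies
$$|f(z)-g(y_n)|\le1-\frac\delta2+\frac3m\le1\qquad\text{for all }n.$$
Extend $g$ to $X_\beta$ by $g(z)=f(z)$. By \eqref{dualpushout} and \eqref{flatnorm} the extension has norm at most $1$, and $|g(z)|\le17/20$. Thus $g\in T_\beta$, and by (a) it is as required.
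\end{proof}

\section{A perturbation principle in the dual of $X/Y$}

Let $Z=X/Y$, and identify $Z^*$ with the space of functionals on $X$ that vanish on $Y$. Put $K=K_\xi$. Since $\|z_\alpha\|\le1$ at every flat step,
$$\tfrac{17}{20}B_{Z^*}\subset K\subset B_{Z^*}.$$

\begin{theo}\label{principle}
For every tame $f\in K$ there is a finite-dimensional subspace $E\subset Z$ such that $f+\rho g\in K$ whenever $g\in B_{Z^*}$ vanishes on $E$.
\end{theo}

\begin{proof}
Call $\alpha$ \emph{exceptional} if $\|f\circ v_\alpha\|>\eta_\alpha$. There are finitely many such ordinals. Let $E$ be spanned by the images in $Z$ of
\begin{itemize}
\item the spaces $v_\alpha(B_\alpha)$, for the exceptional finite steps $\alpha$;
\item the vectors $z_\alpha$, and those $y^\alpha_n$ with $|f(y^\alpha_n)|>1/10$, for the exceptional flat steps $\alpha$.
\end{itemize}
By flatness, $E$ is finite-dimensional. Let $g\in B_{Z^*}$ vanish on $E$, and put $h=f+\rho g$. By \eqref{norm}, it is enough to check that $\|h\circ v_\alpha\|\le1$ for all $\alpha$, and that $|h(z_\alpha)|\le17/20$ at the flat steps.

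If $\alpha$ is not exceptional, then $\|h\circ v_\alpha\|\le\eta_\alpha+\rho\le1$. If it is moreover a flat step, then $|h(z_\alpha)|\le4/5+\rho\le17/20$.

If $\alpha$ is an exceptional finite step, then $h\circ v_\alpha=f\circ v_\alpha$.

If $\alpha$ is an exceptional flat step, then $h(z_\alpha)=f(z_\alpha)$. When $|f(y_n^\alpha)|>1/10$ we have $h(z_\alpha-y_n^\alpha)=f(z_\alpha-y_n^\alpha)$. For the other $n$,
$$|h(z_\alpha-y^\alpha_n)|\le\frac{17}{20}+\frac1{10}+\rho\,\|z_\alpha-y_n^\alpha\|\le1 .$$
So $\|h\circ v_\alpha\|\le1$ by \eqref{flatnorm}.
\end{proof}

\begin{theo}\label{schur}
If $X$ is $\eta$-filtered over $Y$, then $Z=X/Y$ has the Schur property and the Radon--Nikod\'ym property.
\end{theo}

\begin{proof}
Suppose that $(x_k)$ is a normalized weakly null sequence in $Z$. The weak$^*$ closed sets
$$\{f\in K:|f(x_k)|\le\rho/10\text{ for all }k\ge k_0\},\qquad k_0\in\mathbb N,$$
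cover the compact space $K$. By the Baire category theorem, one of them contains a nonempty relatively open set $U\subset K$. By Lemma~\ref{density} there is a tame $f\in U$. Take $E$ as in Theorem~\ref{principle}, and enlarge it by finitely many vectors so that every element of $K$ that agrees with $f$ on $E$ belongs to $U$.

We claim that $\dist(x_k,E)>1/3$ for large $k$. Otherwise, along a subsequence, there would be $e_k\in E$ converging in norm to some $e$, with $\|x_k-e_k\|\le1/3$. Weak lower semicontinuity of the norm would give $\|e\|\le1/3$, and then $1=\lim\|x_k\|\le2/3$.

So there are $k\ge k_0$ and $g\in B_{Z^*}$ vanishing on $E$ with $g(x_k)>1/3$. Both $f$ and $f+\rho g$ belong to $U$, whence $\rho/3<\rho g(x_k)\le\rho/5$. This contradiction proves the Schur property.

For the Radon--Nikod\'ym property we use martingales, as in \cite{BP}. It suffices to show that every uniformly bounded $Z$-valued martingale $(M_n)$, adapted to an increasing sequence $(\Sigma_n)$ of finite $\sigma$-algebras, converges in $L_1(Z)$; see \cite[Section V.3]{DU}. The formula $p(x)=\max_{f\in K}f(x)$ defines an equivalent norm on $Z$. If $f$ is tame and $E$ is as in Theorem~\ref{principle}, the Hahn--Banach theorem gives
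\begin{equation}\label{gain}
p(x)\ge f(x)+\rho\dist(x,E)\qquad(x\in Z).
\end{equation}
This remains true when $E$ is enlarged.

Let $s=\sup_n\EE\, p(M_n)$ and $\delta>0$, and choose $m$ with $\EE\, p(M_m)>s-\rho\delta$. By Lemma~\ref{density} there is a $\Sigma_m$-measurable function $\Phi$, whose finitely many values are tame functionals, such that $\EE\,\Phi(M_m)>s-\rho\delta$. Fix one finite-dimensional space $E$ for which \eqref{gain} holds for all these values. For $n\ge m$ we have $\EE\,\Phi(M_n)=\EE\,\Phi(M_m)$, and so
$$s\ge\EE\, p(M_n)\ge s-\rho\delta+\rho\,\EE\dist(M_n,E).$$
Thus there are uniformly bounded, $\Sigma_n$-measurable, $E$-valued functions $N_n$ with $\EE\|M_n-N_n\|\le\delta$ for $n\ge m$. Along a suitable subsequence of indices $n$, the limit $M'_k=\lim_n\EE(N_n\mid\Sigma_k)$ exists for every $k$. Then $(M'_k)$ is a uniformly bounded martingale in the finite-dimensional space $E$, so it converges in $L_1(E)$. Also $\EE\|M_k-M'_k\|\le\delta$ for every $k$. Hence $\limsup_{k,l}\EE\|M_k-M_l\|\le2\delta$, and $\delta$ was arbitrary.
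\end{proof}

\section{A criterion for the Grothendieck property}

Now let $X$ be any Banach space with property (E) of Proposition~\ref{exists}. Let $\Omega$ be the ball $B_{X^*}$ with the weak$^*$ topology. We view $X$ as a subspace of $C(\Omega)$, and $C(\Omega)^*$ as the space of Radon measures on $\Omega$. The first lemma is a standard compactness argument.

\begin{lem}\label{local}
There is an operator $R:X^*\To C(\Omega)^*$ with $(Rf)|_X=f$ for all $f\in X^*$, and with the following property. Given finite sets $G\subset C(\Omega)$ and $H\subset X^*$, and $\delta>0$, there is an operator $T:\spn G\To X$ such that $\|T\|\le\lambda$, $T$ is the identity on $X\cap\spn G$, and
$$|f(Tg)-(Rf)(g)|<\delta\qquad(f\in H,\ g\in G).$$
\end{lem}

\begin{proof}
For each finite-dimensional $B\subset C(\Omega)$, use (E) to extend the inclusion $B\cap X\To X$ to an operator $T_B:B\To X$ of norm at most $\lambda$. Let $\mathcal U$ be an ultrafilter on the family of these subspaces that contains every set $\{B:B\supset B_0\}$. Put $(Rf)(g)=\lim_{\mathcal U}f(T_Bg)$. For $T$ we can take the restriction of a suitable $T_B$.
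\end{proof}

We shall use the subsequence splitting lemma \cite[Section 5.2]{albiac}. It says that if $\nu$ is a probability measure, every bounded sequence in $L_1(\nu)$ has a subsequence $(\nu_n)$ for which there are pairwise disjoint measurable sets $D_n$ such that the functions $\nu_n-\nu_n1_{D_n}$ form an equi-integrable, hence relatively weakly compact, set.

\begin{lem}\label{disjoint}
If $X$ is not a Grothendieck space, there are a weak$^*$ null sequence $(f_k)$ in $B_{X^*}$ and pairwise disjoint Borel sets $A_k\subset\Omega$ such that the measures $\mu_k=Rf_k$ satisfy $\|\mu_k\|=1$ and $|\mu_k|(\Omega\setminus A_k)\to0$.
\end{lem}

\begin{proof}
There is a weak$^*$ null sequence $(h_n)$ in $X^*$ with no weakly null subsequence, and therefore with no weakly convergent subsequence. The measures $Rh_n$ all lie in $L_1(\nu)$ for some Radon probability measure $\nu$. Passing to a subsequence, we can write $Rh_n=\sigma_n+\tau_n$, where the $\sigma_n$ are concentrated on pairwise disjoint Borel sets $D_n$ and $(\tau_n)$ converges weakly. If a subsequence of $(\sigma_n)$ were norm null, the corresponding subsequence of $h_n=(Rh_n)|_X$ would converge weakly. So we may assume that $\|\sigma_n\|\ge\theta>0$ for all $n$.

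By Mazur's theorem there are successive finite sets $I_1<I_2<\cdots$ and numbers $a_n\ge0$ with $\sum_{n\in I_k}a_n=1$ such that
$$\Big\|\sum_{n\in I_k}a_n(\tau_{2n}-\tau_{2n+1})\Big\|\To0 .$$
Put $h'_k=\sum_{n\in I_k}a_n(h_{2n}-h_{2n+1})$ and $A_k=\bigcup_{n\in I_k}(D_{2n}\cup D_{2n+1})$. The sequence $(h'_k)$ is weak$^*$ null. Up to an error that tends to $0$ in norm, $Rh'_k$ is a measure of norm at least $2\theta$ concentrated on $A_k$. After discarding finitely many terms, we let $f_k=h'_k/\|Rh'_k\|$. Then $\|f_k\|\le\|Rf_k\|=1$, since $f_k=(Rf_k)|_X$.
\end{proof}

We cannot hope to find a copy of $c_0$ in $X$ that is seen by the functionals $f_k$. What we can find is a sequence that behaves almost like the basis of $c_0$ as long as only a few terms are taken at a time.

\begin{lem}\label{bumps}
Let $(f_k)$ be as in Lemma~\ref{disjoint}. There are $k_1<k_2<\cdots$ and vectors $w_n\in X$ such that $f_{k_n}(w_n)>4/5$ for all $n\ge1$, and
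\begin{equation}\label{few}
\Big\|\sum_{n\in A}\pm w_n\Big\|\le\lambda^{|A|}
\end{equation}
for every finite set $A$ and every choice of signs.
\end{lem}

\begin{proof}
Let $\delta=1/20$ and $J_0=\{k:|\mu_k|(\Omega\setminus A_k)<\delta\}$. Together with $k_n$ and $w_n$, we construct infinite sets $J_0\supset J_1\supset\cdots$ such that
\begin{equation}\label{invisible}
\int|w_n|\,d|\mu_k|\le2^{-n}\delta\qquad(k\in J_n).
\end{equation}
Suppose that this has been done for $n\le m$, where $m\ge0$, and that \eqref{few} holds for $A\subset\{1,\dots,m\}$. We shall produce many candidates for $w_{m+1}$ and then select one.

Fix an integer $L\ge2^{m+1}\lambda/\delta$ and distinct $j_1,\dots,j_L\in J_m$, larger than all the indices chosen so far. For $l\le L$ choose a compact set $C_l\subset A_{j_l}$ with $|\mu_{j_l}|(\Omega\setminus C_l)<\delta$, and a function $h_l\in B_{C(\Omega)}$ with $\mu_{j_l}(h_l)>1-\delta$. The sets $C_l$ are pairwise disjoint, so there are disjointly supported continuous functions $\phi_l:\Omega\To[0,1]$ with $\phi_l=1$ on $C_l$. Define
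$$\psi=\max\Big\{0,\ 1-\sum_{n\le m}|w_n|\Big\},\qquad g_l=h_l\phi_l\psi .$$
We have $|h_l-g_l|\le(1-\phi_l)+\sum_{n\le m}|w_n|$. Hence $\mu_{j_l}(g_l)>1-3\delta$ by \eqref{invisible}.

Apply Lemma~\ref{local} to $G=\{w_1,\dots,w_m,g_1,\dots,g_L\}$, $H=\{f_{j_1},\dots,f_{j_L}\}$ and $\delta$. We obtain an operator $T$, and we put $x_l=Tg_l\in X$. Then
$$f_{j_l}(x_l)>1-4\delta=4/5 .$$
Let $A\subset\{1,\dots,m\}$. At a point of $\Omega$ where $\psi>0$ we have $\sum_{n\le m}|w_n|+|g_l|\le1$, and at all other points $g_l=0$. So $\|\sum_{n\in A}\pm w_n\pm g_l\|\le\lambda^{|A|}$, and applying $T$ gives
$$\Big\|\sum_{n\in A}\pm w_n\pm x_l\Big\|\le\lambda^{|A|+1}.$$
Thus each $x_l$ is acceptable as $w_{m+1}$, except possibly for \eqref{invisible}.

The functions $g_l$ are disjointly supported and have norm at most $1$. Hence $\|\sum_l\pm x_l\|\le\lambda$ for all signs, that is, $\sum_l|x_l|\le\lambda$ at every point of $\Omega$. Consequently, for each $k\in J_m$ there is $l\le L$ with
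$$\int|x_l|\,d|\mu_k|\le\lambda/L\le2^{-m-1}\delta .$$
One and the same $l$ works for all $k$ in some infinite set $J_{m+1}\subset J_m$. We put $w_{m+1}=x_l$ and $k_{m+1}=j_l$.
\end{proof}

\begin{theo}\label{criterion}
Every Banach space with properties \textup{(E)} and \textup{(C)} is a Grothendieck space.
\end{theo}

\begin{proof}
Suppose not, and take $f_k$, $k_n$ and $w_n$ from Lemmas~\ref{disjoint} and~\ref{bumps}. Put $y_0=0$ and $y_n=\frac32w_n$ for $n\ge1$. We check that $(y_n)$ is flat. By \eqref{few}, $\|y_n-y_m\|\le\frac32\lambda^2<\frac85$. If some $f\in B_{X^*}$ satisfied $|f(y_n)|>1/10$ for all $n$ in a set $A$ of $20$ elements, then for suitable signs
$$2<\Big\|\sum_{n\in A}\pm y_n\Big\|\le\frac32\,(1.01)^{20}<1.84,$$
which is absurd.

By (C), the sequence has a center $z\in X$. For every $n\ge1$,
$$f_{k_n}(z)\ge f_{k_n}(y_n)-\|z-y_n\|>\frac32\cdot\frac45-1=\frac15 .$$
This is impossible, since $(f_k)$ is weak$^*$ null.
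\end{proof}

\begin{theo}\label{embedding}
For every Banach space $Y$ and every $\varepsilon>0$ there is an infinite-dimensional Banach space $X$, containing $Y$ isometrically, such that
\begin{enumerate}
\item $X$ is a Grothendieck space and an $\mathcal L_{\infty,1+\varepsilon}$-space,
\item $X/Y$ has the Schur property and the Radon--Nikod\'ym property,
\item $|X|\le(|Y|+2)^{\aleph_0}$.
\end{enumerate}
\end{theo}

\begin{proof}
Choose $\lambda\in(1,1.01]$ with $\lambda<1+\varepsilon$, and take $X$ from Proposition~\ref{exists}. Then apply Theorems~\ref{criterion} and~\ref{schur}.
\end{proof}

The Schur property, the Radon--Nikod\'ym property, weak sequential completeness and the absence of copies of $c_0$ are three-space properties: each passes to $X$ when $Y$ and $X/Y$ have it \cite{CG}. The Schur property implies the last two. This gives the following.

\begin{cor}
If a Banach space has any of these four properties, then it embeds isometrically in a nonreflexive Grothendieck space with the same property.
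\end{cor}

Here $X$ is nonreflexive because no infinite-dimensional $\mathcal L_\infty$-space is reflexive. Taking $Y=\{0\}$ in Theorem~\ref{embedding}, we reach the announced example.

\begin{cor}\label{main-result}
There is an infinite-dimensional Grothendieck space of cardinality $\mathfrak c$ with the Schur property and the Radon--Nikod\'ym property. It is nonreflexive and weakly sequentially complete, it does not contain $c_0$, and it fails property \textup{(V)}.
\end{cor}

Property (V) fails because the identity is not weakly compact and there is no copy of $c_0$ for it to preserve. The complexification of this space is an example over the complex field. The number $\varepsilon$ cannot be removed from Theorem~\ref{embedding}: an infinite-dimensional space that is $\mathcal L_{\infty,1+\varepsilon}$ for all $\varepsilon>0$ is an isometric $L_1$-predual, and so contains $c_0$ \cite{zippin}. Finally, an infinite-dimensional dual $\mathcal L_\infty$-space is injective and contains $\ell_\infty$, so our example is not isomorphic to a dual space. The method does not decide whether every dual Grothendieck space has property (V).

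\end{document}
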